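\documentclass[12pt]{article}

\usepackage{a4wide}
\usepackage{amsthm, amssymb, amsmath}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{claim}{Claim}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}

\title{Long loops in the fully packed loop model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The fully packed loop model on the hexagonal lattice has been predicted since the early 1990s to be critical for every loop weight $0<n<2$. We prove that, throughout this range, its loop lengths on the torus do not have exponential tails, or even tails of order $r^{-1-\varepsilon}$. Noncontractible loops may be given any weight that is at least $1$.
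\end{abstract}

\section{Introduction}

Let $\HH$ be the hexagonal lattice. For a positive multiple $L$ of $3$, let $\HH_L$ be the quotient of $\HH$ that forms a torus with $L\times L$ faces. A \emph{loop configuration} of either graph is a spanning subgraph in which every vertex has degree $2$. Its cycles are called \emph{loops}. A loop configuration of $\HH$ may also contain two-way infinite paths.

Given $n,m>0$, the \emph{fully packed loop model} is the probability measure
\[
\PP_L(\omega)=\frac{n^{c(\omega)}\,m^{j(\omega)}}{Z_L}
\]
on the loop configurations of $\HH_L$, where $c(\omega)$ and $j(\omega)$ count the contractible and the noncontractible loops of $\omega$. The number $n$ is the \emph{loop weight}. The number $m$ acts as a boundary condition, and the customary choices are $m=n$ and $m=2$. We write $\ell$ for the number of vertices in the component of $\omega$ that contains a fixed vertex. By symmetry, the law of $\ell$ does not depend on that vertex.

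This is the case $x=\infty$ of the loop $O(n)$ model, in which the loops need not cover every vertex and each edge they use has weight $x$; see \cite{PS} for a survey. The basic question about that model is whether $\ell$ has exponential tails. Following Nienhuis \cite{nienhuis}, it is expected that for $n\le 2$ it does not, once $x\ge x_c(n)=(2+\sqrt{2-n})^{-1/2}$. The fully packed case was studied by Reshetikhin \cite{reshetikhin}, by Bl\"ote and Nienhuis \cite{BN}, by Batchelor, Suzuki and Yung \cite{BSY} and by Kondev, de Gier and Nienhuis \cite{KGN}. Their work predicts that it is critical for all $0<n\le2$, with a universality class of its own.

On the rigorous side, Duminil-Copin, Glazman, Peled and Spinka \cite{DGPS} found long loops at $x=x_c(n)$ for $1\le n\le 2$. After further progress in \cite{CGHP,GL,GM}, Glazman, Harel and Zelesko \cite{GHZ} covered all $1\le n\le 2$ and $1/\sqrt2\le x\le 1$. These proofs rest on positive correlation inequalities that are not available at $x=\infty$. There, as far as we know, the only loop weight below $2$ that has been treated is $n=1$, for which the unused edges form a uniform perfect matching. For that weight, Glazman and Rey \cite{GR} showed that either infinitely many loops surround every face or there is a unique infinite path.

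Here we rule out exponential decay for all $0<n<2$.

\begin{theorem}\label{thm:main}
Let $0<n<2$ and $m\ge1$. There are no constants $C,\varepsilon>0$ such that
\[
\PP_L(\ell\ge r)\le Cr^{-1-\varepsilon}\qquad\text{for all $L$ and all $r\ge 1$.}
\]
\end{theorem}

Some upper bound on $n$ is to be expected, since Duminil-Copin, Peled, Samotij and Spinka \cite{DPSS} proved exponential decay in planar domains when $n$ is large.

We deduce Theorem \ref{thm:main} from a statement about the infinite lattice. By lifting configurations periodically, we regard $\PP_L$ as a measure on the loop configurations of $\HH$. By compactness, every sequence of these measures has a weakly convergent subsequence, and the limit is invariant under translations.

\begin{theorem}\label{thm:limit}
Let $0<n<2$, and let $\mu$ be the weak limit of $\PP_L$ along a sequence $L\to\infty$. Suppose that either
\begin{enumerate}[(i)]
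\item $m=2$, or
\item $m\ge 1$ and $\PP_L(j\ge1)\to0$ along the sequence.
\end{enumerate}
Then, under $\mu$, either there is an infinite path with positive probability, or almost surely every face is surrounded by infinitely many loops.
\end{theorem}

Our setting has a parallel in the study of Kempe changes. Fisk \cite{fisk} simplified a $4$-coloring of a $3$-colorable plane triangulation by interchanging colors inside a region, an operation whose effect on the so-called singular edges is confined to the boundary of the region. In his work on $4$-critical planar graphs, Feghali \cite[Proposition~1]{feghali} observed that one is free to choose which colors to interchange, and used this freedom to avoid one of them. A similar choice of colors appears here. The loops of our model separate the Kempe chains of a $4$-coloring of the triangular lattice, for one of the three ways of splitting the colors into two pairs. Their signed number can be read off from the singular edges, and it is the same for all three splittings.

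This gives the model a threefold symmetry, expressed by complex weights in the manner of Baxter, Kelland and Wu \cite{BKW}. The representation by colorings, the heights and the complex weights are all known in physics \cite{baxter,KGN,reshetikhin}. Counting nested loops by inserting exponentials of the height is also a known device, used for the random-cluster model in \cite{GL,lis}. What we add is a way to draw conclusions from the symmetry without any correlation inequality. We show that it passes to ergodic components, and then use analytic continuation to show that it is incompatible with finite nesting.

\section{Preliminaries}

This section sets up the colorings and derives the symmetry. Throughout, we write
\[
n=2\cos\theta,\qquad 0<\theta<\pi/2 .
\]
We use two classical results.

\begin{lemma}[Pringsheim; see {\cite[Theorem IV.6]{FS}}]\label{lem:pringsheim}
A power series with non-negative coefficients and radius of convergence $z_0\in(0,\infty)$ has no analytic continuation to a neighborhood of the point $z_0$.
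\end{lemma}

\begin{lemma}[Mean ergodic theorem]\label{lem:mean}
Let $(T_v)_{v\in\ZZ^2}$ be a measure-preserving action on a probability space, and let $\mathcal I$ be the $\sigma$-algebra of invariant events. For $X\in L^2$, the average of $X\circ T_v$ over $v\in\{-R,\dots,R\}^2$ converges in $L^2$ to $\EE[X\mid\mathcal I]$ as $R\to\infty$.
\end{lemma}

Let $\TT$ be the triangular lattice dual to $\HH$. We identify the vertices, edges and triangles of $\TT$ with the faces, edges and vertices of $\HH$. A \emph{coloring} is an assignment $\kappa$ of the colors $1,2,3$ to the edges such that every triangle receives all three. Every proper $4$-coloring of the vertices of $\TT$ gives one: name the four colors by the elements of $\ZZ_2^2$, and give each edge the sum of its ends.

The edges with color $2$ or $3$ form a loop configuration $\omega(\kappa)$. Conversely, since $\HH$ is bipartite, the colorings with a given loop configuration are obtained by choosing one of two alternating colorings for each component. The same definitions and remarks apply to $\HH_L$.

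Orient the edges of $\TT$ counterclockwise around each upward triangle. Every triangle is then a directed cycle. Its \emph{sign} is $+1$ if its colors appear in the cyclic order $1,2,3$, and $-1$ otherwise. The singular edges of \cite{feghali,fisk} are exactly those whose two triangles have the same sign. Let $\rho$ be the operation on colorings that permutes the colors by $1\mapsto2\mapsto3\mapsto1$. It preserves the sign of every triangle.

Let $e_1,e_2,e_3$ be the standard basis of $\RR^3$. The \emph{height} of a coloring of $\TT$ is the function $g=(g_1,g_2,g_3)$ on $V(\TT)$ such that
\[
g(y)-g(x)=e_a-\tfrac13(1,1,1)\qquad\text{whenever the directed edge $xy$ has color $a$.}
\]
These increments sum to zero around each triangle, so $g$ exists and is unique up to an additive constant. We take $g_1+g_2+g_3=0$, and we put $h=g_2-g_3$. The increments of $g_1$ depend only on $\omega(\kappa)$. The function $h$ does not change along an edge of color $1$, and changes by $\pm1$ along every other edge. On the torus, only the increments of $g$ and $h$ are defined.

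Let $\Lambda\cong\ZZ^2$ be the group of translations of $\TT$ that preserve each class of its proper vertex $3$-coloring. The directed edges pass through the three classes in cyclic order. Along a path between two vertices of one class, the numbers of forward and backward edges are therefore congruent modulo $3$. Hence
\begin{equation}\label{eq:integer}
g(x+v)-g(x)\in\ZZ^3\qquad\text{for all $x\in V(\TT)$ and $v\in\Lambda$.}
\end{equation}

\begin{lemma}\label{lem:turn}
Let $\kappa$ be a coloring of the plane or the torus, and let $\gamma$ be a loop of $\omega(\kappa)$. If $\gamma$ is noncontractible, choose one of its two sides and call it the inside. Then $h$ has the same increment $\sigma_\gamma\in\{-1,1\}$ along every edge that crosses $\gamma$ towards the inside, and interchanging the colors on $\gamma$ reverses $\sigma_\gamma$. The signs of the triangles on $\gamma$ add up to $6\sigma_\gamma$ if $\gamma$ is contractible, and to $0$ otherwise.
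\end{lemma}

\begin{proof}
In a triangle on $\gamma$, call the edge of color $1$ the \emph{base} and the opposite vertex the \emph{apex}. The loop crosses the two edges at the apex, and $h$ has the same value at both ends of the base. Applying this to consecutive triangles shows that $\sigma_\gamma$ is well defined. The interchange reverses it by the definition of $h$.

The sign of a triangle equals the increment of $h$ from its base to its apex. It is thus $\sigma_\gamma$ if the apex is on the inside, and $-\sigma_\gamma$ if not. In each triangle, $\gamma$ turns through $\pi/3$ towards the apex. A contractible loop turns through $2\pi$ towards its inside in total, which gives the sum $6\sigma_\gamma$. A noncontractible loop has total turning $0$. To see this, lift it to a simple closed curve around a flat cylinder, and apply the Gauss--Bonnet formula to the annulus between the lift and a distant closed geodesic.
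\end{proof}

For a coloring $\kappa$ of the torus, let $M(\kappa)$ be one sixth of the sum of the signs of all triangles. Every triangle lies on exactly one loop, so Lemma \ref{lem:turn} gives
\begin{equation}\label{eq:M}
M(\rho\kappa)=M(\kappa)=\sum_{\gamma\text{ contractible}}\sigma_\gamma .
\end{equation}

A complex function $F$ of a coloring of $\TT$ is \emph{local} if it depends only on the colors of a finite set $W$ of edges. Let $\omega$ be a loop configuration of $\HH$ in which the components that use an edge of $W$ are loops $\gamma_1,\dots,\gamma_k$. On the colorings with loop configuration $\omega$, the value of $F$ is a function $F(\omega,\sigma)$ of the signs $\sigma_a=\sigma_{\gamma_a}$. We define
\[
\widehat F(\omega)=\sum_{\sigma\in\{-1,1\}^k}F(\omega,\sigma)\prod_{a=1}^k p(\sigma_a),
\qquad\text{where}\quad p(\pm1)=\frac{e^{\pm i\theta}}{2\cos\theta}.
\]
Since $p(1)+p(-1)=1$, including further loops in this sum does not alter its value. Since $k\le|W|$, we have $|\widehat F|\le(2/n)^{|W|}\max|F|$.

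We call a probability measure on the loop configurations of $\HH$ \emph{cyclic} if it almost surely has no infinite path and
\[
\EE\,\widehat F=\EE\,\widehat{F\circ\rho}\qquad\text{for every local function $F$.}
\]

\begin{proposition}\label{prop:cyclic}
Let $\mu$ be as in Theorem \ref{thm:limit}. If $\mu$-almost surely there is no infinite path, then $\mu$ is cyclic.
\end{proposition}

\begin{proof}
We first define a function $\chi$ on the colorings of the torus, with $\chi(\rho\kappa)=\chi(\kappa)$. In case (i), let $\chi=1$.

In case (ii), lift $\kappa$ to the plane. For each period $v$ of the torus, the vector $A(v)=g(x+v)-g(x)$ is independent of $x$. As $3$ divides $L$, we have $v\in\Lambda$, so the coordinates of $A(v)$ are integers with sum zero. Consequently
\[
A_2(v)-A_3(v)\equiv A_3(v)-A_1(v)\equiv A_1(v)-A_2(v)\pmod 3 .
\]
Let $\chi(\kappa)=1$ if this residue is zero for every period $v$, and let $\chi(\kappa)=-1/2$ otherwise. This function is invariant under $\rho$.

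We also need to express it through the loops. The $j$ noncontractible loops of $\omega(\kappa)$ are disjoint simple curves, so they are parallel and their homology class is primitive. Choose their insides consistently, and let $\sigma_1,\dots,\sigma_j$ be their signs. Contractible loops contribute nothing to $h(x+v)-h(x)=A_2(v)-A_3(v)$. If $j\ge1$, this number is therefore $\sigma_1+\dots+\sigma_j$ times the intersection number of $v$ with the common homology class, and that intersection number is $1$ for some $v$. It follows, also when $j=0$, that
\begin{equation}\label{eq:chi}
\chi(\kappa)=\cos\Big(\frac{2\pi}{3}(\sigma_1+\dots+\sigma_j)\Big)
=\frac12\prod_{a=1}^j e^{2\pi i\sigma_a/3}+\frac12\prod_{a=1}^j e^{-2\pi i\sigma_a/3}.
\end{equation}

Now let $F$ be a local function depending on the edge set $W$. In both cases, put
\[
F_L(\omega)=n^{-c(\omega)}m^{-j(\omega)}\sum_{\kappa\,:\,\omega(\kappa)=\omega}\chi(\kappa)\,e^{i\theta M(\kappa)}F(\kappa)
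\]
for each loop configuration $\omega$ of $\HH_L$. The mean of $F_L$ under $\PP_L$ is
\[
Z_L^{-1}\sum_\kappa\chi(\kappa)\,e^{i\theta M(\kappa)}F(\kappa).
\]
By \eqref{eq:M}, it is unchanged when $F$ is replaced by $F\circ\rho$. It is thus enough to show that this mean tends to $\EE_\mu\widehat F$.

In the definition of $F_L$, sum first over the signs of the loops that avoid $W$. By \eqref{eq:M}, each contractible one gives a factor $2\cos\theta=n$. Each noncontractible one gives a factor $2=m$ in case (i). In case (ii) it gives a factor $2\cos(2\pi/3)=-1$ in each of the two terms of \eqref{eq:chi}, and $|{-1}|\le m$. At most $|W|$ loops remain, so
\[
|F_L|\le(2+2/n)^{|W|}\max|F|.
\]

Let $E_r$ be the event that every component using an edge of $W$ has at most $r$ vertices. When $L$ is large in terms of $W$ and $r$, the same computation shows that $F_L=\widehat F$ on $E_r$ in case (i), and on $E_r\cap\{j=0\}$ in case (ii). Both $E_r$ and the value of $\widehat F$ on $E_r$ are determined by finitely many edges, and $\mu(E_r)\to1$ as $r\to\infty$. Letting first $L$ and then $r$ tend to infinity finishes the proof.
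\end{proof}

\section{The proofs of Theorems \ref{thm:main} and \ref{thm:limit}}

From here on, we use only that our measure is cyclic and invariant under $\Lambda$. For $v\in\Lambda$, let $T_v$ translate configurations and colorings by $-v$. Fix a basis of $\Lambda$, and let $\Lambda_R$ be the set of its elements whose coordinates lie in $\{-R,\dots,R\}$. The first step is a reduction to ergodic measures.

\begin{lemma}\label{lem:ergodic}
Almost every $\Lambda$-ergodic component of a $\Lambda$-invariant cyclic measure is cyclic.
\end{lemma}

\begin{proof}
The local functions are spanned by countably many local functions $F$ that satisfy $F\circ\rho=\zeta F$ for some cube root of unity $\zeta$. A measure with no infinite paths is cyclic exactly when $\EE\widehat F=0$ for each of these with $\zeta\ne1$. Fix such an $F$. We have to show that $\EE[\widehat F\mid\mathcal I]=0$ almost surely.

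Let $\iota$ interchange the colors $2$ and $3$ everywhere, and put $F^*(\kappa)=\overline{F(\iota\kappa)}$. The operation $\iota$ keeps the loops and reverses their signs, and $p(-\sigma)=\overline{p(\sigma)}$. Hence $\widehat{F^*}$ is the complex conjugate of $\widehat F$. On the other hand, $\iota\rho=\rho^{-1}\iota$ gives
\[
F^*(\rho\kappa)=\overline{F(\rho^{-1}\iota\kappa)}=\overline{\zeta^{-1}F(\iota\kappa)}=\zeta F^*(\kappa).
\]
So the local function $G_v=F\cdot(F^*\circ T_v)$ satisfies $G_v\circ\rho=\zeta^2G_v$. As $\zeta^2\neq1$, we get $\EE\,\widehat{G_v}=0$ for every $v\in\Lambda$.

Almost surely all components are finite. Once $v$ is far enough from the origin, the two factors of $G_v$ therefore depend on disjoint sets of loops, and $\widehat{G_v}=\widehat F\cdot(\widehat{F^*}\circ T_v)$. Both sides are bounded uniformly in $v$, so
\[
\EE\Big[\widehat F\cdot\overline{\widehat F\circ T_v}\Big]\to0\qquad\text{as $v\to\infty$.}
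\]
Averaging over $\Lambda_R$ and applying Lemma \ref{lem:mean}, we obtain $\EE\,\big|\EE[\widehat F\mid\mathcal I]\big|^2=0$.
\end{proof}

We next write out what the cyclic property says about exponentials of the height. Let $q$ be a real function on $V(\TT)$ with finite support and total sum zero. Put $g(q)=\sum_xq(x)g(x)$, which is a local function, and define $h(q)$ in the same way. For a loop $\gamma$, let $q(\gamma)$ be the sum of $q$ over the vertices of $\TT$ inside $\gamma$. Only finitely many loops have $q(\gamma)\ne0$. When there is no infinite path, Lemma \ref{lem:turn} gives $h(q)=\sum_\gamma\sigma_\gamma q(\gamma)$.

For $u=(u_1,u_2,u_3)\in\mathbb C^3$, define
\[
u^+=(u_2,u_3,u_1),\qquad \beta(u)=u_1-\frac{u_2+u_3}{2},\qquad\varphi(u)=\frac{u_2-u_3}{2}.
\]
Then $\sum_au_ag_a(q)=\beta(u)g_1(q)+\varphi(u)h(q)$. Define also
\[
t(s)=p(1)e^{is}+p(-1)e^{-is}=\frac{\cos(\theta+s)}{\cos\theta}=\cos s-\tan\theta\,\sin s .
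\]
For $F=\exp\big(i\sum_au_ag_a(q)\big)$, the mean of $\widehat F$ is
\[
S_q(u)=\EE\Big[e^{i\beta(u)g_1(q)}\prod_\gamma t\big(\varphi(u)q(\gamma)\big)\Big].
\]
Since $\rho$ permutes the coordinates of $g$ cyclically, every cyclic measure satisfies
\begin{equation}\label{eq:S}
S_q(u)=S_q(u^+).
\end{equation}

For a face $x$ of $\HH$, let $N(x)$ be the number of loops surrounding $x$. Only finitely many loops separate two given faces, so $N(x)$ is finite either for all $x$ or for none.

\begin{lemma}\label{lem:final}
Under a $\Lambda$-invariant, $\Lambda$-ergodic cyclic measure, almost surely $N(x)=\infty$ for every face $x$.
\end{lemma}

\begin{proof}
Suppose not. By ergodicity, all the $N(x)$ are then almost surely finite. Every loop surrounds a face, so we can fix a face $o$ such that $N=N(o)$ is nonzero with positive probability.

\begin{claim}\label{cl:N}
There is $z>1$ such that $\EE z^N<\infty$.
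\end{claim}

\begin{proof}
Let $N(x,y)$ count the loops that surround $x$ but not $y$. Fix $y\in o+\Lambda$, let $q=\mathbf 1_o-\mathbf 1_y$, and put
\[
f(s)=S_q(0,s,-s)=\EE\big[t(s)^{N(o,y)}\,t(-s)^{N(y,o)}\big].
\]
The exponents are at most the distance from $o$ to $y$ in $\TT$, so $f$ is continuous.

Let $s$ be real with $|s|<\pi/2-\theta$. The numbers $t(\pm s)$ and $t(\pm s/2)$ are then positive. Since $\beta(s,-s,0)$ is real and $\varphi(s,-s,0)=-s/2$, equation \eqref{eq:S} and the triangle inequality give
\[
f(s)=S_q(s,-s,0)\le f(-s/2).
\]
By iteration, $f(s)\le f(0)=1$.

Now fix $s<0$ so close to zero that $t(s)>1>t(-s)>0$. For every integer $K$ we have
\[
\EE\big[t(s)^{\min(N(o,y),K)}\,t(-s)^{N(y)}\big]\le f(s)\le 1 .
\]
Almost surely, $N(o,y)=N$ for all but finitely many $y$. Averaging over $y\in o+\Lambda_R$ and applying Lemma \ref{lem:mean} gives
\[
\EE\big[t(s)^{\min(N,K)}\big]\cdot\EE\big[t(-s)^{N}\big]\le1 .
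\]
The second factor is positive because $N$ is finite. Letting $K\to\infty$ proves the claim with $z=t(s)$.
\end{proof}

For $v\in\Lambda$, put $D_v=g_1(o+v)-g_1(o)$. Let $q_R$ be $\mathbf 1_o$ minus the uniform probability distribution on $o+\Lambda_R$, and put
\[
B_R=g_1(q_R)=-\frac1{|\Lambda_R|}\sum_{w\in\Lambda_R}D_w .
\]

\begin{claim}\label{cl:B}
The variables $B_R$ converge in $L^2$ to a real variable $B$, and $\EE e^{\eta|B|}<\infty$ for some $\eta>0$. Moreover, $e^{2\pi iB}$ and $e^{\pi i(N-B)}$ are almost surely constant.
\end{claim}

\begin{proof}
Let $s$ be real, and put $b=|t(is/2)|=|t(-is/2)|$. We have $b\geq 1$, and $b\to1$ as $s\to0$. By Claim \ref{cl:N}, we may fix $s>0$ such that $A=\EE b^{4N}$ is finite.

Apply \eqref{eq:S} with $q=\mathbf 1_{o+v}-\mathbf 1_o$ and $u=(-is,0,0)$. Here $\beta(u)=-is$ and $\varphi(u)=0$, while $\beta(u^+)=\varphi(u^+)=is/2$. With the Cauchy--Schwarz inequality, this yields
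\[
\EE e^{sD_v}\le\EE\big[e^{-sD_v/2}\,b^{N(o)+N(o+v)}\big]\le\big(A\,\EE e^{-sD_v}\big)^{1/2}.
\]
The same holds with $-s$ in place of $s$. Both exponential moments are finite, since $D_v$ is bounded for each $v$. Applying the inequality to the larger of the two, we find that
\begin{equation}\label{eq:D}
\EE e^{\pm sD_v}\le A\qquad\text{for all $v\in\Lambda$.}
\end{equation}

In particular, the $D_v$ and the $B_R$ are bounded in $L^2$. We now use the standard argument that a bounded cocycle is a coboundary. From $D_{v+w}=D_v+D_w\circ T_v$ we get
\[
B_R\circ T_v-B_R-D_v=\frac1{|\Lambda_R|}\sum_{w\in\Lambda_R}(D_w-D_{v+w}).
\]
For fixed $v$, all but $O(R)$ terms on the right cancel, so the right side tends to zero in $L^2$. Any weak limit point $B$ of $(B_R)$ therefore satisfies
\begin{equation}\label{eq:cob}
B\circ T_v-B=D_v\qquad\text{for all $v\in\Lambda$.}
\end{equation}
Subtracting a constant if necessary, we may assume that $\EE B=0$. By \eqref{eq:cob}, $B-B_R$ is the average of $B\circ T_w$ over $\Lambda_R$, so $B_R\to B$ in $L^2$ by Lemma \ref{lem:mean}. Jensen's inequality and \eqref{eq:D} give $\EE e^{\pm sB_R}\le A$, and Fatou's lemma gives $\EE e^{\pm sB}\le A$.

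Finally, consider the coloring in which every loop has sign $+1$. For this coloring, $h(o+v)-h(o)=N\circ T_v-N$. Since $g_2=(h-g_1)/2$, equation \eqref{eq:cob} shows that composing with $T_v$ changes $B$ by $g_1(o+v)-g_1(o)$ and changes $(N-B)/2$ by $g_2(o+v)-g_2(o)$. Both changes are integers by \eqref{eq:integer}. Thus $e^{2\pi iB}$ and $e^{\pi i(N-B)}$ are invariant under $\Lambda$, and ergodicity makes them constant.
\end{proof}

Let $\tau=\tan\theta\cdot\EE N$. By Claim \ref{cl:N} and the choice of $o$, we have $0<\tau<\infty$. Let $z_0\in(1,\infty]$ be the radius of convergence of the power series $G(z)=\EE z^N$. For $u\in\RR^3$ put
\[
\Psi(u)=\EE\big[e^{i\beta(u)B}\,t(\varphi(u))^N\big],\qquad\Phi(u)=e^{\tau\varphi(u)}\Psi(u),
\]
whenever the expectation converges absolutely. If $1\le z<z_0$, then Claim \ref{cl:B} and H\"older's inequality give $\EE[e^{\eta|B|}z^N]<\infty$ for some $\eta>0$. The expectation defining $\Psi$ is therefore dominated on a complex neighborhood of each real $u$ with $|t(\varphi(u))|<z_0$. Hence $\Psi$ and $\Phi$ are analytic at every such $u$.

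\begin{claim}\label{cl:Phi}
We have $\Phi(u)=\Phi(u^+)$ for all $u\in\RR^3$ in a neighborhood of the origin.
\end{claim}

\begin{proof}
By \eqref{eq:S}, it suffices to prove that $S_{q_R}(u)\to\Phi(u)$ for small real $u$. Write $\varphi=\varphi(u)$, and let $w_\gamma$ be the proportion of $o+\Lambda_R$ that lies inside the loop $\gamma$. Then $q_R(\gamma)=1-w_\gamma$ if $\gamma$ surrounds $o$, and $q_R(\gamma)=-w_\gamma$ otherwise.

The sum $N_R=\sum_\gamma w_\gamma$ is the average of $N(y)$ over $y\in o+\Lambda_R$, so it tends to $\EE N$ in $L^2$. The sum $\sum_\gamma w_\gamma^2$ is the average, over $y,y'\in o+\Lambda_R$, of the number of loops that surround both $y$ and $y'$. The mean of this number depends only on $y-y'$ and is at most $\EE N$. It tends to zero as $y-y'\to\infty$, by dominated convergence. Hence $\sum_\gamma w_\gamma^2\to0$ in $L^1$.

For each of the $N$ loops around $o$, we have $w_\gamma\to0$ and $t(\varphi q_R(\gamma))\to t(\varphi)$. For the other loops we use $\log t(s)=-s\tan\theta+O(s^2)$, valid near $s=0$. Together with Claim \ref{cl:B}, this shows that
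\[
e^{i\beta(u)B_R}\prod_\gamma t\big(\varphi q_R(\gamma)\big)\ \longrightarrow\ e^{i\beta(u)B}\,t(\varphi)^N\,e^{\tau\varphi}\qquad\text{in probability.}
\]

For real $s$ we have $|t(s)|\le1+|s|\tan\theta\le e^{|s|\tan\theta}$. The left side therefore has modulus at most $\exp\big(|\varphi|\tan\theta\,(N+N_R)\big)$. By the Cauchy--Schwarz and Jensen inequalities, its second moment is at most $\EE\exp(4|\varphi|N\tan\theta)$. For small $\varphi$ this is finite by Claim \ref{cl:N}. So the left side is uniformly integrable, and its mean converges to $\Phi(u)$.
\end{proof}

The largest value of $|t|$ on the real line is $1/\cos\theta$. The next claim will thus let us carry the identity of Claim \ref{cl:Phi} far from the origin.

\begin{claim}\label{cl:G}
We have $G(1/\cos\theta)<\infty$.
\end{claim}

\begin{proof}
We may assume that $z_0\le1/\cos\theta$. The function $s\mapsto t(-s)$ increases from $1$ to $1/\cos\theta$ on $[0,\theta]$, and its derivative is positive on $[0,\theta)$. Let $s_0\in(0,\theta]$ satisfy $t(-s_0)=z_0$. For $u=(0,-s,s)$, Claim \ref{cl:Phi} reads
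\begin{equation}\label{eq:G}
G(t(-s))=e^{3\tau s/2}\,\Psi(-s,s,0)\qquad\text{for small $s$.}
\end{equation}

Note that $\varphi(-s,s,0)=s/2$. For $0<s\le\theta$ we have
\[
0\le\theta-s<\theta+s/2<\pi-(\theta-s),
\]
and so $|t(s/2)|<t(-s)$. The right side of \eqref{eq:G} is thus analytic at every point of $[0,s_0]$, including $s_0$. The left side is analytic on $[0,s_0)$, so \eqref{eq:G} holds on all of $[0,s_0)$.

If $s_0<\theta$, then $s\mapsto t(-s)$ has an analytic inverse near $s_0$, and \eqref{eq:G} continues $G$ analytically to a neighborhood of $z_0$. This contradicts Lemma \ref{lem:pringsheim}. Hence $s_0=\theta$. Letting $s$ increase to $\theta$ in \eqref{eq:G}, we obtain the claim by monotone convergence.
\end{proof}

By Claim \ref{cl:G} and dominated convergence, $\Psi$ and $\Phi$ are defined and continuous on all of $\RR^3$. They are analytic wherever $-\theta<\varphi(u)<\pi-\theta$, since there $|t(\varphi(u))|<1/\cos\theta\le z_0$. The set
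\[
U=\{u\in\RR^3:\ \varphi(u)\text{ and }\varphi(u^+)\text{ lie in }(-\theta,\pi-\theta)\}
\]
is open and convex, and it contains the origin. By Claim \ref{cl:Phi}, the identity $\Phi(u)=\Phi(u^+)$ holds on $U$, and hence on the closure of $U$.

Consider the two points
\[
a=(0,-\theta,\theta)\qquad\text{and}\qquad b=(0,2\pi-\theta,\theta).
\]
We have $\varphi(a)=-\theta$, $\varphi(b)=\pi-\theta$ and $\varphi(a^+)=\varphi(b^+)=\theta/2$, so both lie in the closure of $U$.

Adding $2\pi$ to $u_1$ multiplies the variable whose mean is $\Psi(u)$ by $e^{2\pi iB}$. Adding $2\pi$ to $u_2$ multiplies it by $e^{\pi i(N-B)}$, because $t(s+\pi)=-t(s)$. By Claim \ref{cl:B}, neither operation changes $|\Psi|$. Thus
\[
|\Psi(b^+)|=|\Psi(a^+)|\qquad\text{and}\qquad|\Psi(b)|=|\Psi(a)|=G(1/\cos\theta)>0 .
\]
It follows that
\[
e^{-\tau\theta}\,G(1/\cos\theta)=|\Phi(a)|=|\Phi(a^+)|=|\Phi(b^+)|=|\Phi(b)|=e^{\tau(\pi-\theta)}\,G(1/\cos\theta).
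\]
This forces $\tau=0$, a contradiction.
\end{proof}

The two theorems now follow quickly.

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Suppose that $\mu$-almost surely there is no infinite path. Proposition \ref{prop:cyclic} shows that $\mu$ is cyclic, and Lemma \ref{lem:ergodic} shows the same for almost all of its $\Lambda$-ergodic components. By Lemma \ref{lem:final}, under each such component every face is almost surely surrounded by infinitely many loops. The same then holds under $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that such constants $C$ and $\varepsilon$ exist. The graph $\HH_L$ has $2L^2$ vertices, and a noncontractible loop contains at least $L$ of them. Markov's inequality, applied to the number of vertices on loops of length at least $L$, gives
\[
\PP_L(j\ge1)\le 2L\,\PP_L(\ell\ge L)\le2CL^{-\varepsilon}.
\]
So condition (ii) of Theorem \ref{thm:limit} holds for any subsequential limit $\mu$.

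The event $\{\ell\ge r\}$ depends on finitely many edges, and hence $\mu(\ell\ge r)\le Cr^{-1-\varepsilon}$. In particular, there is almost surely no infinite path. Fix a face $o$, and a straight ray of edges of $\TT$ that starts at $o$. Every loop around $o$ crosses this ray. If it crosses the $r$-th edge, then it has length at least $r$, because it also crosses the opposite ray. Therefore
\[
\EE_\mu N(o)\le\sum_{r\ge1}\mu(\ell\ge r)<\infty .
\]
Both alternatives of Theorem \ref{thm:limit} thus fail, which is a contradiction.
\end{proof}

\section{Final remarks}

When $m=2$, Theorem \ref{thm:limit} applies to every subsequential limit $\mu$, and the inequality $\EE_\mu N(o)\le\EE_\mu\ell$ from the last proof shows that $\EE_\mu\ell=\infty$. In this case, the mean of $\ell$ under $\PP_L$ therefore tends to infinity with $L$.

Our results exclude exponential decay, but they do not give the predicted power law for $\ell$, or loops at every scale. Nor do they decide between the two alternatives of Theorem \ref{thm:limit}. The predictions of \cite{KGN} point to the second.

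\begin{conjecture}
For $0<n<2$ and $m>0$, almost surely there is no infinite path under any subsequential limit of $\PP_L$.
\end{conjecture}

The hypothesis $m\ge1$ was used only in Proposition \ref{prop:cyclic}, to absorb the weight $-1$ that \eqref{eq:chi} gives to noncontractible loops. It allows $m=2$ for every $n$ in our range, and $m=n$ when $n\ge1$. It leaves out the choice $m=n$ when $n<1$, and we do not expect this restriction to be necessary.

\begin{conjecture}
Theorem \ref{thm:main} holds for every $m>0$.
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{BSY} M.~T. Batchelor, J.~Suzuki and C.~M. Yung. Exact results for Hamiltonian walks from the solution of the fully packed loop model on the honeycomb lattice. \emph{Phys. Rev. Lett.}, 73:2646--2649, 1994.

\bibitem{baxter} R.~J. Baxter. Colorings of a hexagonal lattice. \emph{J. Math. Phys.}, 11:784--789, 1970.

\bibitem{BKW} R.~J. Baxter, S.~B. Kelland and F.~Y. Wu. Equivalence of the Potts model or Whitney polynomial with an ice-type model. \emph{J. Phys. A}, 9:397--406, 1976.

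\bibitem{BN} H.~W.~J. Bl\"ote and B.~Nienhuis. Fully packed loop model on the honeycomb lattice. \emph{Phys. Rev. Lett.}, 72:1372--1375, 1994.

\bibitem{CGHP} N.~Crawford, A.~Glazman, M.~Harel and R.~Peled. Macroscopic loops in the loop $O(n)$ model via the XOR trick. \emph{Ann. Probab.}, 53, 2025.

\bibitem{DGPS} H.~Duminil-Copin, A.~Glazman, R.~Peled and Y.~Spinka. Macroscopic loops in the loop $O(n)$ model at Nienhuis' critical point. \emph{J. Eur. Math. Soc.}, 23:315--347, 2021.

\bibitem{DPSS} H.~Duminil-Copin, R.~Peled, W.~Samotij and Y.~Spinka. Exponential decay of loop lengths in the loop $O(n)$ model with large $n$. \emph{Comm. Math. Phys.}, 349:777--817, 2017.

\bibitem{feghali} C.~Feghali. Kempe equivalence of $4$-critical planar graphs. \emph{J. Graph Theory}, 103:139--147, 2023.

\bibitem{fisk} S.~Fisk. Geometric coloring theory. \emph{Adv. Math.}, 24:298--340, 1977.

\bibitem{FS} P.~Flajolet and R.~Sedgewick. \emph{Analytic Combinatorics}. Cambridge University Press, 2009.

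\bibitem{GHZ} A.~Glazman, M.~Harel and N.~Zelesko. Planar percolation and the loop $O(n)$ model. arXiv:2508.20917.

\bibitem{GL} A.~Glazman and P.~Lammers. Delocalisation and continuity in 2D: loop $O(2)$, six-vertex, and random-cluster models. arXiv:2306.01527.

\bibitem{GM} A.~Glazman and I.~Manolescu. Uniform Lipschitz functions on the triangular lattice have logarithmic variations. arXiv:1810.05592.

\bibitem{GR} A.~Glazman and L.~Rey. On loops in the complement to dimers. Preprint, 2024.

\bibitem{KGN} J.~Kondev, J.~de~Gier and B.~Nienhuis. Operator spectrum and exact exponents of the fully packed loop model. \emph{J. Phys. A}, 29:6489--6504, 1996.

\bibitem{lis} M.~Lis. On delocalization in the six-vertex model. \emph{Comm. Math. Phys.}, 383:1181--1205, 2021.

\bibitem{nienhuis} B.~Nienhuis. Exact critical point and critical exponents of $O(n)$ models in two dimensions. \emph{Phys. Rev. Lett.}, 49:1062--1065, 1982.

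\bibitem{PS} R.~Peled and Y.~Spinka. Lectures on the spin and loop $O(n)$ models. arXiv:1708.00058.

\bibitem{reshetikhin} N.~Yu. Reshetikhin. A new exactly solvable case of an $O(n)$-model on a hexagonal lattice. \emph{J. Phys. A}, 24:2387--2396, 1991.

\end{thebibliography}

\end{document}
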